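\documentclass[11pt,a4paper]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Tight Bounds for Online Rounding of\\ Matchings with Vertex Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study online rounding for the $b$-matching problem. Every request $r$ arrives with a fractional assignment $(x_{s,r})$ to the servers and must be given to a single server at once. We develop a randomized algorithm that assigns $r$ to $s$ with probability exactly $x_{s,r}$. For every server $s$ and every capacity $b$, it fills in expectation at least $\E\min\{b,\sum_r x_{s,r}\xi_r\}$ units of that capacity, where the $\xi_r$ are independent exponential variables of mean~1. Thus integrality costs no more than giving each request a random size. We prove that the exponential distribution is best possible in this statement.

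As a consequence, a general-purpose rounding scheme attains the optimal competitive ratio $1-1/e\approx 0.632$ for online matching, whereas multi-way correlated selection was known to give $0.593$. The ratio $1-1/e$ can even be guaranteed to several classes of servers simultaneously. We also determine the optimal randomized competitive ratio in $(k,d)$-graphs, for all $k$ and all capacities, up to an additive $O(1/\sqrt d)$. It equals $1-(1-\kappa)e^{\kappa-1}$, where $\kappa=\min\{1,k/d\}$. For $k<d$, this value was previously attained only with large capacities.
\end{abstract}

\section{Introduction}
Online bipartite matching, introduced by Karp, Vazirani and Vazirani~\cite{KVV}, is much better understood when requests may be split. Fractional algorithms are easy to adapt to degree bounds or fairness requirements, and their guarantees usually carry over to servers of large capacity. For small capacities one needs randomization. The obvious plan is to round a fractional solution online. However, no rounding scheme is lossless on all inputs, and the known schemes lose enough to miss even the classical ratio $1-1/e$. In this paper we give a scheme whose loss is small enough to recover optimal competitive ratios.

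More precisely, let $G=(S\cup R,E)$ be a bipartite graph. The $n$ servers in $S$ are given, and server $s$ has a capacity $b_s\in\mathbb N$. The requests $r=1,2,\ldots$ appear in this order, together with their edges. Each may be matched on arrival to a neighbor with spare capacity. In the \emph{vertex-weighted} problem a request matched to $s$ is worth $w_s>0$; otherwise it is worth~1. A randomized algorithm is $c$-competitive if its expected value is at least $c$ times the offline optimum on every input. Throughout, the input does not depend on the algorithm's random choices.

In the \emph{rounding problem}, request $r$ arrives with \emph{shares} $x_{s,r}\geq 0$ satisfying $\sum_s x_{s,r}=1$. Smaller sums are handled by adding a dummy server. The algorithm immediately assigns $r$ to at most one server, which must have a positive share. The \emph{load} $L_{s,t}$ is the number of requests among the first $t$ that are assigned to $s$. A server of capacity $b$ keeps $\min\{b,L_{s,t}\}$ of them. We compare the load with
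\[
X_{s,t}=\sum_{r\le t}x_{s,r}\,\xi_r .
\]
Here and below, $\xi,\xi_1,\xi_2,\ldots$ are exponential random variables of mean~1, independent of each other and of everything else.

Two settings illustrate why it is useful to round arbitrary shares.

\smallskip
\emph{Shared platforms}: The servers belong to several operators, each entitled to a fraction of the traffic. The platform should give a guarantee to each operator, and not only for the total value.

\smallskip
\emph{Targeted advertising}: Naor and Wajc~\cite{NW} call $G$ a \emph{$(k,d)$-graph} if every server $s$ has at least $kb_s$ neighbors and every request has at most $d$. A fractional algorithm can exploit this by reserving a share of $1/d$ on $kb_s$ edges of each server.

\medskip
{\bf Related work:}
The {\sc Ranking} algorithm~\cite{KVV} has the optimal competitive ratio $1-1/e$, and Aggarwal et al.~\cite{AGKM} extended it to vertex weights. For large capacities, deterministic balancing algorithms approach the same ratio~\cite{KP,MSVV}.

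Fahrbach et al.~\cite{FHTZ} introduced online correlated selection. The work closest to ours is the multi-way scheme of Gao et al.~\cite{G}. It leaves a server with total share $y$ empty with probability at most $\exp(-y-y^2/2-\frac{4-2\sqrt3}{3}y^3)$, which yields a $0.593$-competitive matching algorithm. Hosseini et al.~\cite{HHIS} used it to give each class of servers a $0.593$-fraction of its proportional share. For divisible requests they obtained $1-1/e$. Schemes for edge weights were developed by Blanc and Charikar~\cite{BC} and by Huang et al.~\cite{HPYZ}, who use races of exponential clocks. Farhadi and Hajiaghayi~\cite{FH} report a ratio of $0.6$ for edge-weighted matching with free disposal.

Buchbinder et al.~\cite{BNW} identified a restricted family of fractional matchings that can be rounded online without loss. Naor et al.~\cite{NSW} round any fractional matching while retaining a $0.652$-fraction of every edge. The loss tends to zero if all shares do~\cite{BSVW}. Online vector balancing~\cite{KRR} keeps deviations on a constant scale, which is useful for large capacities but not for capacity~1.

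For $(k,d)$-graphs with $k\ge d$, the optimal deterministic ratio was found by Naor and Wajc~\cite{NW} for unit capacities and by Albers and Schubert~\cite{AS} for all capacities. It tends to~1 as the capacities grow. For $k\le d$ and large capacities, Cohen and Peng~\cite{CP} proved the tight ratio $1-(1-k/d)(1-1/d)^{d-k}$. For $d$-regular graphs with unit capacities, Cohen and Wajc~\cite{CW} gave a randomized algorithm with ratio $1-O(\sqrt{\log d/d})$. Feng et al.~\cite{FLWZ} compared {\sc Ranking} with correlated selection. The former has the better guarantee in general graphs, the latter in regular graphs.

\medskip
{\bf Our contributions:}
In Section~\ref{sec:alg} we prove our main result. There is an online rounding algorithm that assigns $r$ to $s$ with probability $x_{s,r}$ and satisfies
\begin{equation}\label{eq:main}
\E\min\{b,L_{s,t}\}\ \ge\ \E\min\{b,X_{s,t}\}\qquad\text{for all servers $s$, times $t$ and integers $b\ge1$.}
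\end{equation}
It needs no knowledge of capacities or weights, and the shares are arbitrary. Our algorithm {\sc RankAuction} achieves~(\ref{eq:main}) up to an additive $\varepsilon$ in polynomial time. The exact statement follows by compactness.

In Section~\ref{sec:ub} we show that~(\ref{eq:main}) is the strongest guarantee of its form. If it holds with another distribution of mean~1 in place of the exponential one, then that guarantee is implied by~(\ref{eq:main}).

In Section~\ref{sec:ext} we round a balancing algorithm and obtain the ratio $1-1/e$, for arbitrary capacities and vertex weights. To our knowledge, no earlier rounding scheme for arbitrary shares reaches this ratio. The guarantee holds for several classes of servers at once, which raises the factor $0.593$ of~\cite{HHIS} to the optimal $1-1/e$.

In Section~\ref{sec:comp} we turn to $(k,d)$-graphs. Let $\kappa=\min\{1,k/d\}$ and
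\[
c^*=1-(1-\kappa)e^{\kappa-1}.
\]
We achieve the ratio $c^*-2/\sqrt{b_{\min}d}$, where $b_{\min}$ is the smallest capacity, and Section~\ref{sec:ub} gives an upper bound of $c^*+1/d$. For large $d$, randomization therefore does as well with unit capacities as any algorithm does with large ones. At $\kappa=1-1/e$, for instance, {\sc Ranking} and uniform shares each guarantee about $0.632$, while $c^*\approx0.745$.

The proof of~(\ref{eq:main}) builds on the critical-rank argument for {\sc Ranking}~\cite{KVV,DJK} and its economic interpretation~\cite{EFFS}. It also uses the regret-matching form~\cite{HM} of Blackwell's approachability theorem~\cite{B}. The new step is to choose different bid functions for each request, so as to control the whole distribution of every critical rank.

Our result has two limitations. Inequality~(\ref{eq:main}) concerns prefixes of the request sequence, not arbitrary subsets, so it does not settle edge-weighted matching or AdWords with general bids. Moreover, for a server that receives only a few large shares, the bound of~\cite{G} can be stronger.

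\section{An optimal online rounding algorithm}\label{sec:alg}
Every server $s$ has \emph{slots} $(s,1),(s,2),\ldots$, each of which can hold one request. Slot $(s,j)$ has a \emph{rank} $Y_{s,j}$, drawn uniformly from $(j-1,j]$. All ranks are independent.

For each request $r$, server $s$ is given a continuous, non-increasing \emph{bid function} $u_{s,r}:[0,\infty)\to[0,\infty)$. Every free slot $(s,j)$ bids $u_{s,r}(Y_{s,j})$, and the highest positive bid wins $r$. Ties go to the server of smaller index, and within a server to the slot of smaller index. Hence the slots of a server are filled in order. Let $\pi_r$ be the winning bid, with $\pi_r=0$ if there is no winner.

The bid functions are built from
\[
v_{x,c}(z)=\max\{0,\,1-e^{(z-c)/x}\},\qquad x,c>0 .
\]
The function $v_{1,1}$ is the one used in~\cite{AGKM}. For a finite set $I$ of pairs $(s,c)$ with $x_{s,r}>0$, a vector $\lambda\in\mathbb R_{\ge0}^I$ defines
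\begin{equation}\label{eq:bids}
u_{s,r}=\sum_{c:(s,c)\in I}\lambda_{s,c}\,v_{x_{s,r},c}.
\end{equation}
In particular, a server with share~0 bids~0.

Algorithm~\ref{alg} chooses $\lambda$ by simulation. The subroutine {\sc Trial}, defined after Lemma~\ref{lem:step}, uses fresh ranks. Consequently, \emph{the bid functions are independent of the actual ranks}. We write $Q^+$ for the coordinatewise positive part of a vector $Q$.

\begin{algorithm}[ht]
\caption{\textsc{RankAuction} with accuracy $\varepsilon$}\label{alg}
\While{a new request $r$ arrives}{
 $M\leftarrow\lceil 2r(r+1)/\varepsilon\rceil$\;
 $I\leftarrow\{(s,c): x_{s,r}>0,\ c\in\{1/M,2/M,\ldots,r+M\}\}$\;
 $K\leftarrow 4r^2M^2|I|$ and $Q_0\leftarrow 0\in\mathbb R^I$\;
 \For{$i=1,\ldots,K$}{
  $\lambda^i\leftarrow Q_{i-1}^+$, \ $g^i\leftarrow\textsc{Trial}(\lambda^i)$, \ $Q_i\leftarrow Q_{i-1}-g^i$\;
 }
 Draw $J$ uniformly from $\{1,\ldots,K\}$ and store the bid functions (\ref{eq:bids}) given by $\lambda^J$\;
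 Assign $r$ to the free slot with the highest positive bid, if there is one\;
}
\end{algorithm}

We first analyze the auctions for arbitrary fixed bid functions. We will compare runs that have the same ranks and bid functions but different sets of slots. A bid $y$ of server $s$ \emph{beats} a run at request $r$ if $y>0$ and one of the following holds in that run: there is no winner; the winning bid is less than $y$; or it equals $y$ and belongs to a server of larger index than $s$. The following monotonicity property is familiar from the analysis of {\sc Ranking}.

\begin{fact}\label{fact}
Suppose that run $A$ starts with a subset of the slots of run $A'$. Then, at every request, the winning bid in $A$ is at most that in $A'$, and every bid that beats $A'$ also beats $A$.
\end{fact}
\begin{proof}
It suffices to show that the free slots of $A$ always form a subset of those of $A'$. This inclusion survives a request: if the winner in $A'$ is free in $A$, then it also wins in $A$.
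\end{proof}

Let $A_{s,j}$ be the run in which the slots $(s,j),(s,j+1),\ldots$ are deleted. We say that $s$ has \emph{reached} the point $z>0$ by time $t$ if, for some $r\le t$, its bid $u_{s,r}(z)$ beats $A_{s,\lceil z\rceil}$ at $r$. Decreasing $z$ can only raise this bid and delete more slots. By Fact~\ref{fact}, the reached points therefore form an interval starting at~0. Its length is the \emph{level} $\ell_{s,t}$. Levels are non-decreasing in $t$, and $\ell_{s,0}=0$.

We also have $\ell_{s,t}\le t$. Indeed, a point of $(j-1,j]$ can only be reached at a request before which the first $j-1$ slots of $s$ have been filled in $A_{s,j}$.

\begin{lemma}\label{lem:level}
For fixed bid functions, with expectations taken over the ranks, the following hold.
\begin{enumerate}
\item[(a)] $\E\min\{b,L_{s,t}\}=\E\min\{b,\ell_{s,t}\}$ for every integer $b\ge1$.
\item[(b)] $\E\,\pi_r=\sum_s\E\int_{\ell_{s,r-1}}^{\ell_{s,r}}u_{s,r}(z)\,dz$.
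\item[(c)] $u_{s,r}(\ell_{s,r})\le\pi_r$ for every $s$ and every choice of the ranks.
\end{enumerate}
\end{lemma}
\begin{proof}
While slot $(s,j)$ is free, no later slot of $s$ wins, so the actual run agrees with $A_{s,j}$. Thus $(s,j)$ wins $r$ if and only if $r$ is the first time by which $s$ has reached $Y_{s,j}$. Whether a fixed point $z\in(j-1,j]$ is reached does not depend on $Y_{s,j}$. For any measurable $f\ge0$, it follows that
\[
\E\big[f(Y_{s,j})\,\one[(s,j)\text{ wins }r]\big]=\int_{j-1}^{j}f(z)\Pr[\ell_{s,r-1}<z<\ell_{s,r}]\,dz .
\]
The sum of the right-hand sides over $j$ is $\E\int_{\ell_{s,r-1}}^{\ell_{s,r}}f(z)\,dz$. For (a), let $f$ be the indicator of $(0,b]$ and sum over $r\le t$. For (b), let $f=u_{s,r}$ and sum over $s$.

For (c), let $z>\ell_{s,r}$. The bid $u_{s,r}(z)$ does not beat $A_{s,\lceil z\rceil}$ at $r$. Hence it is zero or at most the winning bid of that run, and Fact~\ref{fact} gives $u_{s,r}(z)\le\pi_r$. Now let $z$ decrease to $\ell_{s,r}$ and use continuity.
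\end{proof}

By part (a), it suffices to control the levels. We would like request $r$ to be as good for $s$ as adding $x_{s,r}\xi$ to its level. To measure this, define $\psi_{x,c}(z)=\E\min\{c,z+x\xi\}$. This function equals $z+x(1-e^{(z-c)/x})$ for $z\le c$, and $c$ for $z\ge c$. Therefore
\begin{equation}\label{eq:psi}
\psi_{x,c}'=v_{x,c}\qquad\text{and}\qquad\psi_{x,c}(z)=\min\{c,z\}+x\,v_{x,c}(z).
\end{equation}
The \emph{surplus} of a pair $(s,c)$ at request $r$ is
\[
\sigma_{s,c}=\min\{c,\ell_{s,r}\}-\psi_{x_{s,r},c}(\ell_{s,r-1}).
\]
The next lemma is the core of the proof. Any given non-negative combination of the surpluses can be made non-negative in expectation.

\begin{lemma}\label{lem:step}
Fix any bid functions for the requests before $r$ and any $\lambda\in\mathbb R^I_{\ge0}$. If request $r$ uses the bid functions~(\ref{eq:bids}), then $\sum_{(s,c)\in I}\lambda_{s,c}\,\E\,\sigma_{s,c}\ge0$.
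\end{lemma}
\begin{proof}
Writing $x=x_{s,r}$, we obtain from (\ref{eq:psi})
\[
\sigma_{s,c}=\psi_{x,c}(\ell_{s,r})-\psi_{x,c}(\ell_{s,r-1})-x\,v_{x,c}(\ell_{s,r})
=\int_{\ell_{s,r-1}}^{\ell_{s,r}}v_{x,c}(z)\,dz-x\,v_{x,c}(\ell_{s,r}).
\]
Multiplying by $\lambda_{s,c}$ and summing gives
\[
\sum_{(s,c)\in I}\lambda_{s,c}\,\sigma_{s,c}=\sum_s\int_{\ell_{s,r-1}}^{\ell_{s,r}}u_{s,r}(z)\,dz-\sum_s x_{s,r}\,u_{s,r}(\ell_{s,r}).
\]
The first sum on the right has expectation $\E\,\pi_r$ by Lemma~\ref{lem:level}(b). The second is at most $\pi_r$ by Lemma~\ref{lem:level}(c), because the shares sum to~1.
\end{proof}

We can now define {\sc Trial}$(\lambda)$. It draws fresh ranks and a uniform point $z\in(0,r]$. It uses the stored bid functions for the requests before $r$, and those given by $\lambda$ for $r$. For each $s$, it simulates $A_{s,\lceil z\rceil}$ to find the indicators $a_s$ and $a_s'$ that $s$ has reached $z$ by time $r$ and by time $r-1$, respectively. It returns the vector $g\in\mathbb R^I$ with
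\[
g_{s,c}=r\big(a_s\one[z\le c]-a_s'\,v_{x_{s,r},c}(z)\big)-\psi_{x_{s,r},c}(0).
\]
We have $|g_{s,c}|\le r+1\le2r$. Since levels are at most $r$ and $\psi'=v$, the average of $g_{s,c}$ over $z$ is the surplus $\sigma_{s,c}$ of the simulated run.

\begin{lemma}\label{lem:one}
In {\sc RankAuction}, for every request $r$, server $s$ and real number $c$,
\[
\E\min\{c,\ell_{s,r}\}\ \ge\ \E\min\{c,\ell_{s,r-1}+x_{s,r}\xi\}-\frac{\varepsilon}{r(r+1)},
\]
where the expectations include all random choices of the algorithm.
\end{lemma}
\begin{proof}
The claim is trivial if $x_{s,r}=0$ or $c\le0$, so assume that both are positive. In every coordinate, $Q_i^+\le|\lambda^i-g^i|$. Hence, in the Euclidean norm,
\[
\|Q_i^+\|^2\le\|Q_{i-1}^+\|^2-2\langle\lambda^i,g^i\rangle+4r^2|I| .
\]
Conditioned on the stored bid functions and on $\lambda^i$, the inner product has non-negative expectation by Lemma~\ref{lem:step}. Thus $\E\|Q_K^+\|^2\le4r^2|I|K=K^2/M^2$, and every coordinate of $Q_K$ has expectation at most $K/M$.

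The actual ranks are independent of the stored bid functions and of $\lambda^i$, just as the ranks of the $i$-th trial are. So, given $J=i$, the actual surplus vector has expectation $\E\,g^i$. For $(s,c)\in I$, this yields
\[
\E\,\sigma_{s,c}=\frac1K\sum_{i=1}^K\E\,g^i_{s,c}=-\frac1K\,\E\,(Q_K)_{s,c}\ge-\frac1M .
\]

For general $c>0$, let $c'$ be the largest element of $\{0,1/M,\ldots,r+M\}$ that is at most $c$. Put $W=\ell_{s,r-1}+x_{s,r}\xi$. We have just shown that
\[
\E\min\{c,\ell_{s,r}\}\ge\E\min\{c',\ell_{s,r}\}\ge\E\min\{c',W\}-1/M .
\]
If $c\le r+M$, then replacing $c'$ by $c$ increases the last expectation by at most $1/M$. Otherwise $c'=r+M$. Since $W\le r+\xi$, the increase is then at most $\E(\xi-M)^+=e^{-M}\le1/M$. The total error is at most $2/M\le\varepsilon/(r(r+1))$.
\end{proof}

\begin{theorem}\label{th:main}
{\sc RankAuction} satisfies $\E\min\{b,L_{s,t}\}\ge\E\min\{b,X_{s,t}\}-\varepsilon$ for all $s$, $t$ and integers $b\ge1$. It processes request $r$ in time polynomial in $n$, $r$ and $1/\varepsilon$. Moreover, there is a randomized online algorithm that satisfies~(\ref{eq:main}) exactly and assigns each request $r$ to each server $s$ with probability $x_{s,r}$.
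\end{theorem}
\begin{proof}
Let $\varepsilon_t=\sum_{r\le t}\varepsilon/(r(r+1))<\varepsilon$. We show by induction on $t$ that
\[
\E\min\{c,\ell_{s,t}\}\ge\E\min\{c,X_{s,t}\}-\varepsilon_t\qquad\text{for all real }c.
\]
This is clear for $t=0$. For the induction step, condition on $y=x_{s,t}\xi_t$ and note that $\min\{c,z+y\}=y+\min\{c-y,z\}$. The induction hypothesis at $c-y$ gives
\[
\E\min\{c,\ell_{s,t-1}+x_{s,t}\xi_t\}\ge\E\min\{c,X_{s,t}\}-\varepsilon_{t-1},
\]
and Lemma~\ref{lem:one} completes the step. The first claim now follows from Lemma~\ref{lem:level}(a), applied conditionally on the bid functions.

Up to request $r$, only the first $r$ slots of each server matter. The numbers $|I|$ and $K$ are polynomial, and each trial simulates at most $n$ runs of $r$ auctions. This proves the time bound, where arithmetic, exponentials and uniform samples have unit cost.

For the exact statement, describe an online algorithm by giving, for each finite input, the distribution of its assignments. Each distribution is a point in a finite-dimensional simplex. A family of such points comes from an online rounding algorithm if and only if it uses only positive shares and is consistent under deleting the last request. Indeed, one can then sample each assignment conditionally on the earlier ones. These conditions are closed in the product of the simplices, which is compact by Tychonoff's theorem. The families that satisfy~(\ref{eq:main}) up to $\varepsilon$ form a non-empty closed set, and these sets are nested. Hence some family belongs to all of them and satisfies~(\ref{eq:main}).

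Finally, letting $b\to\infty$ in~(\ref{eq:main}) gives $\E L_{s,t}\ge\sum_{r\le t}x_{s,r}$. Summed over $s$, the left side is at most $t$ and the right side equals $t$. So equality holds for all $s$ and $t$. Taking differences in $t$ gives the assignment probabilities.
\end{proof}

\begin{corollary}\label{cor}
The exact algorithm satisfies $\E f(L_{s,t})\le\E f(X_{s,t})$ for every convex function $f$ on $[0,\infty)$ that is linear between consecutive integers. In particular, $\mathrm{Var}(L_{s,t})\le\frac14+\sum_{r\le t}x_{s,r}^2$.
\end{corollary}
\begin{proof}
Such an $f$ is an affine function plus a non-negative combination of the functions $z-\min\{b,z\}$ with integers $b\ge1$. The first claim follows from~(\ref{eq:main}) and $\E L_{s,t}=\E X_{s,t}$. For the second, let $f$ interpolate $z^2$ at the integers and use $f(z)\le z^2+1/4$.
\end{proof}

For comparison, independent rounding has variance $\sum_{r\le t}x_{s,r}(1-x_{s,r})$.

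\section{Upper bounds}\label{sec:ub}
We first show that the exponential distribution cannot be replaced by a better one, even for unit capacities.

\begin{theorem}\label{th:opt}
Let $\eta,\eta_1,\eta_2,\ldots$ be i.i.d.\ non-negative random variables of mean~1. Suppose that, for every number of servers, some online rounding algorithm guarantees $\Pr[L_{s,t}\ge1]\ge\E\min\{1,\sum_{r\le t}x_{s,r}\eta_r\}$ on all inputs. Then $\E\min\{b,\sum_{r\le t}x_{s,r}\eta_r\}\le\E\min\{b,X_{s,t}\}$ for all shares and all $b$.
\end{theorem}
\begin{proof}
Fix a rational $c>0$ and an integer $m>c$. Let $n\ge m$ be such that $cn/m$ is an integer. The input starts with $n(1-c/m)$ requests, each giving a share of $1/n$ to every server. After them at least $cn/m$ servers are empty. One last request gives a share of $1/m$ to each server in a uniformly random set $T$ of size $m$.

The last request fills at most one server. So the expected number of servers of $T$ that remain empty is at least $\E(N-1)^+$, where $N$ is the size of the intersection of $T$ with a fixed set of $cn/m$ servers. As $n\to\infty$, the variable $N$ becomes binomial with parameters $m$ and $c/m$, and this bound tends to $c-1+(1-c/m)^m$.

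On the other hand, the assumed guarantee holds for every fixed $T$. It bounds the same expectation from above by
\[
m\,\E\Big(1-\frac1n\sum_{r\le n(1-c/m)}\eta_r-\frac{\eta}{m}\Big)^+ .
\]
By the law of large numbers, this tends to $\E(c-\eta)^+$. Letting $m\to\infty$, we obtain $\E(c-\eta)^+\ge c-1+e^{-c}$. Equivalently,
\[
\E\min\{c,\eta\}\le1-e^{-c}=\E\min\{c,\xi\}.
\]
The inequality $\E\min\{c,\eta\}\le\E\min\{c,\xi\}$ extends to all $c>0$ by continuity and is trivial for $c\le0$. Hence replacing the variables $\eta_r$ by $\xi_r$, one at a time, never decreases $\E\min\{b,\sum_r x_{s,r}\eta_r\}$.
\end{proof}

Next we consider $(k,d)$-graphs. The following bound is essentially that of Cohen and Peng~\cite{CP}. We include a proof that covers every capacity.

\begin{theorem}\label{th:ub}
For every uniform capacity $b$, no randomized online algorithm has a competitive ratio greater than $c^*+1/d$ on $(k,d)$-graphs.
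\end{theorem}
\begin{proof}
We may assume $k<d$. Let $m=d-k$, and number $d$ servers in uniformly random order. First, $kb$ requests adjacent to all servers arrive. Then, for $i=m,m-1,\ldots,1$, there is a round of $b$ requests adjacent to the servers numbered $1,\ldots,i$. This is a $(k,d)$-graph with optimum $db$.

By symmetry, the server with any given number receives at most $\kappa b$ of the initial requests in expectation. During round $i$ the order of its $i$ servers is still uniform, so each number $j\le i$ receives at most $b/i$ requests in expectation. The expected size of the matching, divided by $b$, is therefore at most
\[
k\kappa+\sum_{j=1}^m\min\Big\{1,\kappa+\sum_{i=j}^m\frac1i\Big\}\le k\kappa+1+\int_0^m\min\Big\{1,\kappa+\ln\frac my\Big\}\,dy .
\]
Here we used $\sum_{i=j}^m1/i\le\ln(m/(j-1))$ for $j\ge2$. The integral equals $m(\kappa+1-e^{\kappa-1})$. Dividing by $d$ gives $\kappa^2+(1-\kappa)(\kappa+1-e^{\kappa-1})+1/d=c^*+1/d$.
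\end{proof}

\section{Variable server capacities and vertex weights}\label{sec:ext}
By Theorem~\ref{th:main}, designing a randomized algorithm reduces to a deterministic task: choose shares online so that $\sum_sw_s\,\E\min\{b_s,X_{s,t}\}$ is large. In this section and the next, we round with the exact algorithm and discard assignments that exceed a capacity.

We adapt the usual balancing rule and its primal-dual analysis~\cite{KP,MSVV,DJK}. Let $\Gamma=1-1/e$ and
\[
h(z)=\max\{0,1-e^{z-1}\},\qquad\varphi(z)=\min\{1,z\}+h(z).
\]
Then $\varphi'=h$ and $\varphi(0)=\Gamma$. On $[0,\infty)$, the function $h$ is non-increasing with values in $[0,\Gamma]$. The next identity explains why exponential sizes cause no loss in the analysis.

\begin{lemma}\label{lem:id}
If $Z\ge0$ is independent of $\xi$ and $a\ge0$, then $\E\varphi(Z+a\xi)-\E\varphi(Z)=a\,\E h(Z+a\xi)$.
\end{lemma}
\begin{proof}
We have $\varphi(Z+a\xi)-\varphi(Z)=a\int_0^\infty h(Z+ay)\,\one[\xi>y]\,dy$. Take expectations, and note that $\Pr[\xi>y]=e^{-y}$ is also the density of $\xi$.
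\end{proof}

Let the servers be partitioned into \emph{classes}. Class $C$ has an entitlement $q_C>0$, where $\sum_Cq_C\le1$. Let $\textsc{Opt}_C$ be the maximum weight of a fractional $b$-matching into $C$ that uses at most $q_C$ of each request. The dual linear program is
\[
\min\ \sum_{s\in C}b_s\alpha_s+q_C\sum_r\beta_r\quad\text{s.t.}\quad\alpha_s+\beta_r\ge w_s\ \ (\{s,r\}\in E,\ s\in C),\qquad\alpha,\beta\ge0 .
\]

Each class runs the following rule, which we call {\sc SmoothBalance}. Let $D_{s,r}=\E h(X_{s,r}/b_s)$. Given the earlier shares, this is a continuous, non-increasing function of $x_{s,r}$. If $r$ has neighbors in $C$, the rule distributes $q_C$ among them so that, for some $\beta_r\ge0$,
\begin{equation}\label{eq:bal}
w_sD_{s,r}\le\beta_r\ \text{ for all these neighbors, with equality if }x_{s,r}>0 .
\end{equation}
Such shares exist: they are the maximizers, over the simplex, of the concave function with partial derivatives $w_sD_{s,r}$. If $r$ has no neighbor in $C$, let $\beta_r=0$. Unused shares go to the dummy server.

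\begin{theorem}\label{th:class}
Rounding {\sc SmoothBalance} gives every class $C$ an expected weight of at least $(1-1/e)\,\textsc{Opt}_C$, for arbitrary capacities and vertex weights.
\end{theorem}
\begin{proof}
Let $t$ be the last request. By Lemma~\ref{lem:id} and~(\ref{eq:bal}), request $r$ increases $w_sb_s\,\E\varphi(X_{s,\cdot}/b_s)$ by $w_sx_{s,r}D_{s,r}=x_{s,r}\beta_r$. Put $\alpha_s=w_s(\Gamma-D_{s,t})\ge0$. Then
\[
w_s\,\E\min\{b_s,X_{s,t}\}=w_sb_s\big(\E\varphi(X_{s,t}/b_s)-D_{s,t}\big)=b_s\alpha_s+\sum_rx_{s,r}\beta_r .
\]
By Theorem~\ref{th:main}, the expected weight of $C$ is at least $\sum_{s\in C}b_s\alpha_s+q_C\sum_r\beta_r$. For an edge $\{s,r\}$ with $s\in C$, we have $\beta_r\ge w_sD_{s,r}\ge w_sD_{s,t}$, and so $\alpha_s+\beta_r\ge\Gamma w_s$. Weak duality finishes the proof.
\end{proof}

With one class and $q_C=1$, this recovers the ratio of~\cite{KVV,AGKM}, which cannot be improved. Now take $m$ classes, unit capacities and weights, and $q_C=1/m$. The value of a fractional matching is concave in the available amounts of the requests. Hence, however the requests are split into $m$ fractional bundles, the bundle that is worst for $C$ is worth at most $\textsc{Opt}_C$ to it. So $\textsc{Opt}_C$ is at least the proportional share defined in~\cite{HHIS}, and every class receives a $(1-1/e)$-fraction of that share in expectation.

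\section{Analysis of the competitive ratio in $(k,d)$-graphs}\label{sec:comp}
We now consider the unweighted problem in $(k,d)$-graphs. We assume $k\le d$, since a larger $k$ can be replaced by $d$. Thus $\kappa=k/d$.

We modify {\sc SmoothBalance} by reserving shares. Let $a_{s,r}=1/d$ if $r$ is one of the first $kb_s$ neighbors of $s$, and $a_{s,r}=0$ otherwise. The degree bounds give $\sum_sa_{s,r}\le1$ and $\sum_ra_{s,r}=\kappa b_s$.

Reserved shares are counted before they arrive. Let $Z_{s,r}$ be $X_{s,r}/b_s$ plus an independent copy of $\xi/(db_s)$ for each reserved share of $s$ still outstanding after request $r$. Then $G_s:=Z_{s,0}$ is a sum of $kb_s$ such copies. After the last request $t$, we have $Z_{s,t}=X_{s,t}/b_s$.

Redefine $D_{s,r}=\E h(Z_{s,r})$. For a request $r$ that has neighbors, choose shares $x_{s,r}\ge a_{s,r}$ on its edges, with sum~1, so that $x_{s,r}>a_{s,r}$ only if $D_{s,r}$ is largest among the neighbors. They exist for the same reason as in~(\ref{eq:bal}). Let $\beta_r$ be this largest value, and let $\beta_r=0$ if $r$ has no neighbor.

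\begin{theorem}\label{th:kd}
Rounding these shares gives a competitive ratio of at least $c^*-2/\sqrt{b_{\min}d}$ on $(k,d)$-graphs with arbitrary capacities. If all capacities are equal, the ratio is also at least $1-1/e$.
\end{theorem}
\begin{proof}
Let $H=\max_s\E h(G_s)$ and $\gamma=\min_s\E\varphi(G_s)-\kappa H$. We first prove that the algorithm is $\gamma$-competitive. Since $x_{s,r}\ge a_{s,r}$, the values $D_{s,r}$ are non-increasing in $r$. Hence all $D_{s,r}$ and all $\beta_r$ are at most $H$.

In distribution, $Z_{s,r-1}=W+a_{s,r}\xi/b_s$ and $Z_{s,r}=W+x_{s,r}\xi/b_s$ for a common variable $W$ independent of $\xi$. Applying Lemma~\ref{lem:id} to both gives
\[
b_s\big(\E\varphi(Z_{s,r})-\E\varphi(Z_{s,r-1})\big)=x_{s,r}D_{s,r}-a_{s,r}D_{s,r-1}\ \ge\ x_{s,r}\beta_r-a_{s,r}H .
\]
To see the inequality, note that $D_{s,r}=\beta_r$ if $x_{s,r}>a_{s,r}$. Otherwise the left side is~0 and the right side is $a_{s,r}(\beta_r-H)\le0$. Summing over $r$ yields
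\[
\E\min\{b_s,X_{s,t}\}\ge b_s\alpha_s+\sum_rx_{s,r}\beta_r,\qquad\text{where }\alpha_s=\E\varphi(G_s)-\kappa H-D_{s,t}.
\]
By Theorem~\ref{th:main}, the expected size of the matching is at least $\sum_sb_s\alpha_s+\sum_r\beta_r$. Every edge $\{s,r\}$ satisfies $\beta_r\ge D_{s,t}$, and hence $\alpha_s+\beta_r\ge\gamma$.

It remains to check that $\alpha_s\ge0$. Apply Lemma~\ref{lem:id} to the $kb_s$ summands of $G_s$ in turn. As $h$ is non-increasing,
\begin{equation}\label{eq:G}
\E\varphi(G_s)\ge\Gamma+\kappa\,\E h(G_s).
\end{equation}
Together with $D_{s,t}\le\E h(G_s)$ and $h\le\Gamma$, this gives $\alpha_s\ge\Gamma-(1-\kappa)\E h(G_s)-\kappa H\ge0$. So the algorithm is $\gamma$-competitive by weak duality.

Finally we estimate $\gamma$. For equal capacities, (\ref{eq:G}) states that $\gamma\ge\Gamma$. In general, $G_s$ has mean $\kappa$ and variance $\kappa/(b_sd)\le1/(b_{\min}d)$. Both $\varphi$ and $h$ are 1-Lipschitz. Therefore
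\[
\gamma\ge\varphi(\kappa)-\kappa h(\kappa)-\frac2{\sqrt{b_{\min}d}}=c^*-\frac2{\sqrt{b_{\min}d}} .\qedhere
\]
\end{proof}

Theorems~\ref{th:ub} and~\ref{th:kd} show that, for every $k$ and every uniform capacity $b$, the optimal randomized competitive ratio on $(k,d)$-graphs lies between $c^*-2/\sqrt{bd}$ and $c^*+1/d$.

\end{document}
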